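# Linear-size obstructions and a constant-factor approximation for Euler genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a fixed finite set of local rules reduces every graph of Euler genus $g$ to a minor with $O(g)$ edges and the same Euler genus. Consequently, the excluded minors for Euler genus at most $g$, and those for the non-orientable surface of genus $g$, have $O(g)$ edges, which is optimal. Euler genus also has a linear kernel and a polynomial-time constant-factor approximation algorithm. Orientable genus behaves differently: its excluded minors can have quadratic size, and approximating it is equivalent to approximating Min UnCut.

## 1. Introduction

Write $\mathbb S_h$ and $\mathbb N_g$ for the sphere with $h$ handles and with $g$ cross-caps. Write $\mathrm{eg}(G)$ and $\mathrm{og}(G)$ for the Euler genus and orientable genus of a graph $G$.

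McDiarmid and Wood [MW] proved that an edge-maximal graph on a surface of Euler genus $g$ is only $O(g)$ edges short of a triangulation. Davies and Thomassen [DT] found the sharp bound for edge-maximal embeddings. We prove a linear bound on the other side of the boundary of embeddability, for the *minimal non-embeddable* graphs. This addresses two long-standing problems.

**The size of excluded minors.** An excluded minor for a surface is a minor-minimal graph that does not embed in it. Robertson and Seymour [RS] proved that each surface has finitely many. Seymour [S] bounded their size by a doubly exponential function of $g$. Houdaigoui and Kawarabayashi improved this to $g^{O(\log^3 g)}$ [HK1], and in 2026 to $g^{2+o(1)}$ [HK2]. The lower bound they record is $\Omega(g)$.

**Approximating the genus.** Computing the Euler genus is NP-hard, and the existence of a constant-factor approximation has been open [CS, KS1]. For general $n$-vertex graphs, Kawarabayashi and Sidiropoulos [KS1] find an embedding of Euler genus $O(g^{256}\log^{189}n)$, which gives ratio $O(n^{1-\alpha})$ for some $\alpha>0$. A polylogarithmic ratio is known for bounded degree [KS2].

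Let $\|G\|=|V(G)|+|E(G)|$.

**Theorem 1.** *There are an absolute constant $\kappa$ and an $O(\|G\|^2)$-time algorithm that, given a graph $G$, computes a minor $G^*$ of $G$ such that:*

1. *$G^*$ has at most $\kappa\cdot\mathrm{eg}(G)$ edges and no isolated vertices;*
2. *$\mathrm{eg}(G^*)=\mathrm{eg}(G)$, and for each $g\ge1$, $G^*$ embeds in $\mathbb N_g$ if and only if $G$ does;*
3. *any embedding of $G^*$ can be converted in time $O(\|G\|^2)$ into an embedding of $G$ of no larger Euler genus.*

**Corollary 2.** *Every excluded minor for $\mathbb N_g$, or for the class of graphs of Euler genus at most $g$, has at most $\kappa(g+2)$ edges.*

The disjoint union of $g+1$ copies of $K_5$ shows that this is optimal up to the constant.

**Corollary 3.** *Euler genus and non-orientable genus have kernels with $O(g)$ edges. They also have deterministic quadratic-time constant-factor approximation algorithms, which output an embedding.*

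For orientable surfaces the picture is different. *Min UnCut* asks for the fewest edges whose deletion makes a graph bipartite.

**Theorem 4.**

*(a) For $h\ge1$, the surface $\mathbb S_h$ has an excluded minor with $(2h+2)(4h+3)$ edges.*

*(b) Approximating orientable genus and approximating the value of Min UnCut reduce to each other in polynomial time, with a constant-factor loss in the ratio. In particular, orientable genus has a randomized polynomial-time $O(\sqrt{\log n})$-approximation.*

Part (a) is a short deduction from two known theorems. By (b), orientable genus is NP-hard to approximate within any constant factor under the Unique Games Conjecture [K]. The hardness theorem for Min UnCut in the recent preprint [O] removes the need for that conjecture.

Our constant $\kappa$ is enormous, and we prove no new upper bound on excluded minors for orientable surfaces.

**Method and credits.** The main step is Proposition 11: a planar piece attached to the rest of a graph at $s$ vertices can be simplified unless it has $O(s)$ edges, whatever the genus of the rest. Its proof has two ingredients.

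The first is a logarithmic bound on nested cycles. Bounds of this kind go back to Mohar [M] and Seymour and Thomas [ST], and a bound in terms of $s$ appears in [HK2]. We prove the form we need. The second is a finite-state argument in the tradition of [S, L] and of protrusion replacement [B+].

To pass from planar pieces to arbitrary graphs, we use the ordered-sequence argument of [MW], which builds on [JW].

## 2. Preliminaries

Graphs are finite and may have loops and parallel edges. See [MT] for background.

Let $M$ be a compact surface, possibly disconnected and with boundary. Cap its boundary circles with discs, and let $\gamma(M)$ be the sum of the Euler genera of the components. To track orientability, put
$$w(M)=\begin{cases}\gamma(M)+\tfrac12&\text{if every component of $M$ is orientable,}\\ \gamma(M)&\text{otherwise.}\end{cases}$$

A *ribbon structure* $\Pi$ on $G$ is a surface made from a disc for each vertex and a band for each edge. Its boundary circles are its *faces*. The arcs in which faces run along vertex discs are its *corners*. If $G$ has $c$ components and $\Pi$ has $F$ faces, then
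$$\gamma(\Pi)=2c-|V(G)|+|E(G)|-F\le |E(G)|.$$
We write $\Pi|H$ for the restriction to a subgraph $H$. A graph drawn in $M$ inherits a ribbon structure with $\gamma\le\gamma(M)$. We use the following standard facts.

**(F1)** Attaching a band raises $\gamma$ by $0$ if it joins different components, by $2$ if it joins different boundary circles of one component, and by $0$ or $1$ otherwise. A band that destroys orientability raises $\gamma$. Contracting a non-loop edge does not change the surface. Hence $\gamma$ and $w$ do not increase under taking minors, and $\sum_i\gamma(\Pi|H_i)\le\gamma(\Pi)$ for vertex-disjoint subgraphs $H_i$.

**(F2)** We have $\mathrm{eg}(G)=\min_\Pi\gamma(\Pi)$, and $2\,\mathrm{og}(G)$ is the minimum over orientable $\Pi$. Put $\mu(G)=\min_\Pi w(\Pi)$. Then $\mathrm{eg}(G)=\lfloor\mu(G)\rfloor$. For $g\ge1$, $G$ embeds in $\mathbb N_g$ if and only if $\mu(G)\le g$.

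**(F3)** A simple $n$-vertex graph of Euler genus at most $g$ has at most $3(n+g)$ edges, and at most $2(n+g)$ if it is bipartite.

**(F4)** If $G_1$ and $G_2$ share at most two vertices, then $\mathrm{eg}(G_1\cup G_2)\ge\mathrm{eg}(G_1)+\mathrm{eg}(G_2)$. This is due to Archdeacon, Miller and Richter; see [MW].

### Pieces

A *piece* is a graph $A$ with a specified set $S$ of vertices, called *terminals*. It is *planar* if the graph $A$ is planar; the terminals need not lie on a common face. The notation $A\cup B$ always means that $B$ shares exactly the vertices $S$, and no edges, with $A$.

**Crude gluing.** If $A$ is planar with $s$ terminals, then every ribbon structure $\Pi$ on $B$ extends to one on $A\cup B$ with $\gamma\le\gamma(\Pi)+2s$. To see this, take a disjoint planar copy of $A$, join the two copies of each terminal by a band, and contract these bands.

A *minor* of a piece is obtained by deleting edges, deleting isolated non-terminals, and contracting non-loop edges with at most one terminal end. The terminal set stays the same.

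Let $A'$ and $A$ be fixed pieces with the same terminals. We say that $A'$ *lifts to* $A$ if there is a linear-time procedure that, given any $B$ and any ribbon structure $\Pi'$ on $A'\cup B$, returns a ribbon structure $\Pi$ on $A\cup B$ with $w(\Pi)\le w(\Pi')$. Readers interested only in Corollary 2 may ignore running times.

A piece is *reducible* if some proper minor of it lifts to it. In that case, replacing it by this minor preserves $\mu(A\cup B)$ for every $B$.

For $X\subseteq E(A)$, the *subpiece* $A[X]$ consists of the edges in $X$ and their ends. Its terminal set $T(X)$ consists of those ends that lie in $S$ or are incident with an edge outside $X$. Every subpiece of an irreducible piece is irreducible, since the rest of $A$ can be regarded as part of $B$.

**Lemma 5.** *In an irreducible planar piece, every subpiece with an edge has at least two terminals. If a subpiece has exactly two terminals, and they are joined by a path using none of its edges, then it is a single edge.*

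*Proof.* A planar piece with at most one terminal can be added to any ribbon structure without changing $w$. So its edgeless minor lifts to it. This proves the first statement.

Let $A_0$ be as in the second statement, with terminals $u,v$. The first statement, applied to its components, shows that $A_0$ contains a $u$–$v$ path. So the edge $uv$ is a minor of $A_0$. The outside path shows that $A_0+uv$ is planar. Thus $A_0$ can be drawn along the band of an edge $uv$ without changing $w$, and that edge lifts to $A_0$. ∎

## 3. Nested cycles

**Lemma 6.** *Let $A$ be an irreducible planar piece with $s$ terminals, drawn in the sphere, and let $\ell\geq1$ satisfy $(9/8)^{\ell-1}>2s$. Then $A$ has no disjoint cycles $D_0,\dots,D_{3\ell}$ bounding closed discs $\Delta_0\subset\dots\subset\Delta_{3\ell}$ that contain no terminal.*

*Proof.* Suppose such cycles exist, and let $e$ be an edge of $D_0$. We show that $A-e$ lifts to $A$.

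For $1\le i\le\ell$, let $R_i$ be the subgraph drawn in the closed annulus between $D_{3i-2}$ and $D_{3i}$. These subgraphs are disjoint. In Steps 1 and 2, fix $i$ and write $R=R_i$.

**Step 1: a cycle with only two bridges.** Consider cycles $C$ in $R$ that are disjoint from $D_{3i-2}$ and $D_{3i}$ and separate them in the sphere. One such cycle is $D_{3i-1}$. Let $K$ and $K'$ be the components of $R-V(C)$ containing $D_{3i-2}$ and $D_{3i}$, respectively. Choose $C$ to maximize $|V(K)|+|V(K')|$.

Each of $K,K'$ has at least three neighbours on $C$:

- For $K$, consider the edges that lie in $\Delta_{3i-2}$ or have an end in $K$. The terminals of this subpiece are the neighbours of $K$ on $C$. Any two are joined outside the subpiece along $C$, so Lemma 5 applies.
- For $K'$, consider the edges in $\Delta_{3i}$ with no end in $K'$. The terminals of this subpiece are the neighbours of $K'$ on $C$. Any two are joined through $K'$, so Lemma 5 applies again.

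Let $T$ be the set of vertices of $C$ with a neighbour in $K\cup K'$. It divides $C$ into paths, called *segments*. A *stray bridge* is an edge outside $C$ with both ends on $C$, or a component of $R-V(C)$ other than $K,K'$ together with its edges to $C$. A stray bridge is a subpiece whose terminals are its attachments on $C$. We claim that there is none.

Let $x,y$ be distinct attachments of a stray bridge, and let $P$ be an $x$–$y$ path through that bridge. Of the three faces of $C\cup P$, one contains neither $K$ nor $K'$. It is bounded by $P$ and an $x$–$y$ arc $I$ of $C$. Replacing $I$ by $P$ gives a cycle that avoids and separates $K$ and $K'$. By maximality, no interior vertex of $I$ is in $T$. Thus $x$ and $y$ lie in a common segment.

If a segment had an interior vertex, then that segment and all stray bridges attached to its interior would form a subpiece contradicting Lemma 5. Hence $T=V(C)$, and any two attachments of a stray bridge are consecutive on $C$.

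A stray bridge with at most one attachment contradicts Lemma 5. So does one with exactly two attachments, taken together with the edge of $C$ between them. If one has three or more, then $C$ is a triangle, and this bridge, $K$ and $K'$ give a $K_{3,3}$ minor. This proves the claim.

Thus every edge at $C$ that is not in $C$ is either *inner*, going to $K$, or *outer*, going to $K'$.

**Step 2: surgery along $C$.** Let $G=A\cup B$, let $\Pi$ be a ribbon structure on $G-e$, and put $r_i=\gamma(\Pi|R_i)$. Let $\Delta$ be the disc bounded by $C$ that contains $D_0$. Obtain $O_i$ from $G$ by deleting the vertices of $A$ in the interior of $\Delta$. We extend $\Pi|O_i$ to a ribbon structure $\Pi_i$ on $G$ with
$$\gamma(\Pi_i)\le\gamma(\Pi|O_i)+8r_i.\tag{1}$$

The surface $U=\Pi|C$ is an annulus or a Möbius band. The inner and outer edges attach to its boundary $\partial U$.

If $r_i=0$, then $\Pi|R$ lies in a sphere, and the connected graph $K'$ lies on one side of $C$. So $C$ bounds a face of $\Pi|O_i$. Fill this face with $\Delta$. This proves (1) in this case.

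Suppose $r_i\ge1$. Remove from $\partial U$ the attachments of the outer edges. Call a remaining component a *gap* if an inner edge attaches to it. We show that each circle of $\partial U$ has at most $r_i+1$ gaps.

In $\Pi|R$, contract $K$ and $K'$ to single vertices and delete the resulting loops. Replace $U$ by one vertex disc for each circle of $\partial U$. This amounts to cutting along a closed curve and capping, so it does not increase $\gamma$.

On a circle with $t\ge2$ gaps, keep one inner edge in each gap and one outer edge between each pair of consecutive gaps. These edges form a connected bipartite ribbon graph with three vertices and $2t$ edges. Inner and outer edges alternate around the new vertex, so every face has length at least four. There are therefore at most $t$ faces, and
$$r_i\ge 2-3+2t-t=t-1.$$

Hence there are at most $2(r_i+1)\le4r_i$ gaps in total. Each gap is part of the boundary of $\Pi|O_i$ and runs along consecutive vertices of $C$. Discarding redundant gaps and trimming overlaps gives at most $4r_i$ disjoint subpaths of $C$, each running along a gap, that contain all ends on $C$ of inner edges.

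Take a separate copy of $\Delta$, with its drawing. For each subpath, attach one band from that subpath on $\partial\Delta$ to the corresponding arc of its gap. Join the two copies of each vertex of the subpath by parallel lines in this band. Contract these lines and discard the duplicate parts of $C$. This draws $G$ in a surface with $\gamma\le\gamma(\Pi|O_i)+8r_i$, proving (1).

**Step 3: some surgery succeeds.** There are three cases.

If some $r_i=0$, then (1) and (F1) give $w(\Pi_i)=w(\Pi|O_i)\le w(\Pi)$.

If $8r_i<r_1+\dots+r_{i-1}$ for some $i$, then $\gamma(\Pi_i)<\gamma(\Pi)$ by (1) and (F1), because $O_i,R_1,\dots,R_{i-1}$ are disjoint.

Otherwise $r_1+\dots+r_\ell\ge(9/8)^{\ell-1}>2s$. Since $B,R_1,\dots,R_\ell$ are disjoint, $\gamma(\Pi|B)+2s<\gamma(\Pi)$. Crude gluing then gives a ribbon structure on $G$ with smaller $\gamma$ than $\Pi$.

For fixed $A$, all these constructions take linear time. So $A-e$ lifts to $A$, a contradiction. ∎

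**Corollary 7.** *An irreducible planar piece with $s\ge2$ terminals has treewidth $O(\sqrt s\log s)$.*

*Proof.* Take $\ell=O(\log s)$ as in Lemma 6. By the planar grid theorem [RST], a planar graph of treewidth at least a suitable constant times $k$ contains a subdivided $k\times k$ wall.

If $k$ is a sufficiently large constant times $\ell\sqrt s$, the wall contains $s+1$ families of $3\ell+1$ disjoint nested cycles, whose outermost cycles bound disjoint closed discs. This holds in any drawing in the sphere, since a wall is a subdivision of a 3-connected planar graph. One of these discs contains no terminal, contradicting Lemma 6. ∎

## 4. The size of irreducible planar pieces

We first show that the size is bounded by some function of the number of terminals. Corollary 7 will then force that function to be linear.

**Lemma 8.** *Suppose a face of $\Pi$ passes in order through $4j$ corners that lie alternately at two distinct vertices $u$ and $v$. Then at most $2j$ local operations at $u$ and $v$ give a ribbon structure on the same graph with $\gamma=\gamma(\Pi)-j$.*

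*Proof.* Direct the face. Each of its corners then induces an orientation of its vertex disc. Two corners at the same vertex *agree* if they induce the same orientation.

To *flip* at two corners of a vertex, cut its disc along a chord between them and reglue with a half twist. The cut divides the face into two arcs. If the corners disagree, the flip closes each arc into a separate face, so $\gamma$ drops by one. If they agree, the flip rejoins the arcs into one face with one arc reversed, so $\gamma$ is unchanged.

Let $a,a',b,b'$ be the first four corners, with $a,b$ at $u$. If either pair $a,b$ or $a',b'$ disagrees, flip there. Otherwise flip at $a,b$. Since $a'$ and $b'$ lie on different arcs, they now disagree, and we flip there.

In each case $\gamma$ drops by one. The arc containing the other $4j-4$ corners has not been cut, so we can repeat. ∎

**Lemma 9.** *For each $s$, the irreducible planar pieces with terminal set $S=\{1,\dots,s\}$ fall into finitely many types, such that any piece lifts to any other of the same type.*

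*Proof.* We may assume $s\ge2$. A *context* is a compact surface $M$ with finitely many disjoint boundary arcs labelled by terminals, where every terminal occurs as a label. An *insertion* of a piece $A$ in $M$ adds a disc for each non-terminal and a band for each edge. A band end at a terminal $u$ must be attached within an arc labelled $u$.

Let $c_A(M)$ be the least value of $w$ over all insertions. For planar $A$, (F1) and crude gluing give
$$\gamma(M)\le c_A(M)\le\gamma(M)+2s+\tfrac12.$$

Put $L=(2s^4+s)s^2(4s+2)$. Call a context *small* if it has at most $L$ arcs, every component and every boundary circle contains an arc, and every component has $\gamma\le1$. There are finitely many small contexts up to homeomorphism. Define the *type* of $A$ to be the restriction of $c_A$ to small contexts. Since $2c_A$ is integer-valued, there are finitely many types.

Let $A'$ and $A$ have the same type, let $\Pi'$ be a ribbon structure on $A'\cup B$, and put $M_0=\Pi'|B$. *Mark* each corner of $M_0$ at which an edge of $A'$ attaches, and also one corner at each terminal. The *word* of a face is the cyclic sequence of terminals at its marked corners, with consecutive repetitions merged.

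Two cases are settled by crude gluing of $A$:

- If $\gamma(\Pi')>\gamma(M_0)+2s$, glue $A$ crudely to $M_0$.
- Suppose some word has length at least $s^2(4s+2)$. Then some ordered pair $uv$ of distinct terminals occurs consecutively in it at least $4s+2$ times. Use Lemma 8 to lower $\gamma(M_0)$ by $2s+1$, and then glue $A$ crudely.

In both cases the result has smaller $\gamma$ than $\Pi'$. Assume that neither applies.

We bound the number of faces with a marked corner. A *bridge* of $A'$ is an edge between terminals, or a component of $A'-S$ with its edges to $S$. By Lemma 5, every bridge has at least two attachments. No two bridges have the same two-element set of attachments: each would be a single edge, and a duplicate edge is reducible. By planarity, any three terminals are attachments of at most two bridges. So there are at most $s^3$ bridges.

Suppose a bridge with a non-terminal vertex attaches to $f$ faces of $M_0$. Contract its non-terminals to one vertex, and keep one edge to each of these faces. Add these $f$ bands to $M_0$ one at a time. Each joins different boundary circles, and at most $s$ join different components. Hence
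$$2(f-s)\le\gamma(\Pi')-\gamma(M_0)\le2s,$$
so $f\le2s$. This also holds for single-edge bridges. Thus at most $2s^4+s$ faces have a marked corner, and their words have total length at most $L$.

Make $M_0$ a context by taking, for each letter of each word, one arc that meets the corresponding run of marked corners and contains all attachments in that run. Then $\Pi'$ is an insertion of $A'$. Conversely, any insertion of $A$ gives a ribbon structure on $A\cup B$: slide the attachments along each arc into a corner at the appropriate terminal.

Now discard the components of $M_0$ without arcs, and cap the circles without arcs. Remove handles and cross-caps until each orientable component has $\gamma=0$ and each non-orientable component has $\gamma=1$. This gives a small context $M$.

Insertions in $M$ correspond to insertions in $M_0$, and their values of $\gamma$ differ by a constant. An insertion in $M_0$ is orientable exactly when the corresponding insertion in $M$ and all discarded components are orientable. Since $c_A(M)=c_{A'}(M)$, an optimal insertion of $A$ in $M$ therefore gives a ribbon structure $\Pi$ on $A\cup B$ with $w(\Pi)\le w(\Pi')$.

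For fixed $A,A'$, the procedure only traces faces, tests orientability, makes a bounded number of flips and consults a finite table. It takes linear time. ∎

**Lemma 10.** *For each $s$, irreducible planar pieces with $s$ terminals have a bounded number of edges.*

*Proof.* Let $A$ be such a piece. Add to $E(A)$ one element $*$, regarded as incident with all terminals. For a subset $X$ of this ground set, let $\lambda(X)$ count the vertices incident with both $X$ and its complement. Then $\lambda$ is symmetric and submodular, and $\lambda(X)=|T(X)|$ when $*\notin X$.

Adding $S$ to every bag of a tree decomposition shows that $\lambda$ has branch-width at most $\mathrm{tw}(A)+s+1$. By Corollary 7, this is at most some $b=b(s)$.

Geelen, Gerards and Whittle [GGW, Theorem 2.1] proved that every integer-valued symmetric submodular function has a *linked* branch decomposition of optimal width. Root such a decomposition at the leaf $*$. Each edge of this binary tree displays the set of edges of $A$ below it. Linkedness implies the following: for displayed sets $X\subseteq X'$, the minimum of $\lambda(Z)$ over $X\subseteq Z\subseteq X'$ is attained by a set displayed on the tree path between them.

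Let $q$ bound the number of types for each number of terminals up to $b$. If $A$ has sufficiently many edges, the tree has a long path from the root. Every sufficiently long sequence in $\{0,\dots,b\}$ has $q+1$ equal terms with no smaller term between them. So there are $k\le b$ and sets $X_0\subsetneq\dots\subsetneq X_q$ such that every $|T(X_i)|$ equals $k$, and $|T(Z)|\ge k$ whenever $X_0\subseteq Z\subseteq X_q$.

By Menger's theorem, there are $k$ disjoint paths from $T(X_0)$ to $T(X_q)$ with edges in $X_q\setminus X_0$. Each $T(X_i)$ meets every path, and hence meets each exactly once. Name the terminals of $A[X_i]$ by the paths containing them.

For $i<j$, contract the subpaths between $T(X_i)$ and $T(X_j)$, and delete the rest of $X_j\setminus X_i$. This shows that $A[X_i]$ is a proper minor of $A[X_j]$. Two of these $q+1$ irreducible pieces have the same type. By Lemma 9 the larger is reducible, a contradiction. ∎

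**Proposition 11.** *There is an absolute constant $\kappa_0$ such that every irreducible planar piece with $s$ terminals has at most $\kappa_0s$ edges.*

*Proof.* Put $p(x)=x-x^{3/4}$, which is increasing for $x\ge1$. We prove the bound $\kappa_0p(s)$ by induction on $s$.

For $s\le1$ there are no edges. Fix a sufficiently large absolute constant $s_0$. By Lemma 10, we can choose $\kappa_0$ so that the bound holds for $2\le s\le s_0$.

Let $s>s_0$. By Corollary 7 and the standard separator property of treewidth, there is a set of $z=O(\sqrt s\log s)$ vertices that separates $A$ into two sides, each with at most $2s/3$ terminals outside the separator. So $E(A)$ splits into two subpieces with at most $s_1+z$ and $s_2+z$ terminals, for some reals $s_1,s_2\in[s/3,2s/3]$ with sum $s$.

As $s_0$ is large, $s_i+z<s$ and $2z\le0.17s^{3/4}$. Also $(1/3)^{3/4}+(2/3)^{3/4}>1.17$. Induction and concavity of $x^{3/4}$ give
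$$|E(A)|\le\kappa_0\bigl(p(s_1+z)+p(s_2+z)\bigr)\le\kappa_0\bigl(s+2z-1.17s^{3/4}\bigr)\le\kappa_0p(s).\qquad∎$$

## 5. Proof of the main theorem

The next lemma is a form of a known planarization bound [DV]. We include a proof that covers all surfaces.

**Lemma 12.** *For every integer $r\ge1$, an $n$-vertex graph of Euler genus $g$ can be made planar by deleting at most $n/r+2rg$ vertices.*

*Proof.* We may assume that the graph is connected and embedded in a surface $\Sigma$ of Euler genus $g$. Take a breadth-first search tree. Delete the layers in one residue class modulo $r$, chosen to contain at most $n/r$ vertices.

Let $G_a$ be the subgraph of the original graph induced by the layers up to $a$; it is empty if $a<0$. Let $W_a\subseteq H_1(\Sigma;\mathbb F_2)$ be the span of its cycles, and put $d_a=\dim W_a\le g$.

For each $a$ in the chosen residue class, consider the slab strictly between layers $a$ and $a+r$. Choose $d_{a+r}-d_a$ fundamental cycles of $G_{a+r}$ that span $W_{a+r}$ modulo $W_a$. Delete their vertices in the slab. Each cycle has at most two vertices in each layer, so these deletions total at most $2rg$ over all slabs.

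Every cycle in what remains of a slab is homologous to a sum of cycles disjoint from that remainder. Thus the mod 2 intersection form vanishes on the remainder. The rank of this form is $\gamma$ of the induced ribbon structure, so the remainder is planar. ∎

Fix an integer $r$. A *cluster* in $G$ is a connected set $K$ of at most $r$ vertices, each of degree at most $r$. Let $A_K$ be the piece formed by the edges with an end in $K$, with terminal set $N(K)$. It has at most $r^2$ edges and at most $r^2$ terminals.

A *local piece* is either some $A_K$, or the union of $A_K$ and $A_{K'}$ for distinct clusters with the same two-element neighbourhood. Such clusters are disjoint, since they are components of $G-N(K)$.

**Proposition 13.** *There are absolute constants $r$ and $\kappa$ with the following property. If $G$ is simple, has no isolated vertex and has no reducible local piece, then $|E(G)|\le\kappa\cdot\mathrm{eg}(G)$.*

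*Proof.* Let $m=|E(G)|$ and $g=\mathrm{eg}(G)$. Note that $|V(G)|\le2m$.

Lipton and Tarjan [LT] showed that deleting $O(n/\sqrt r)$ vertices from an $n$-vertex planar graph can leave components with at most $r$ vertices. Apply Lemma 12, then this result, and also delete all vertices of degree greater than $r$. We obtain a set $Y$ such that every component of $G-Y$ is a cluster and
$$y:=|Y|\le c_0m/\sqrt r+2rg,\tag{2}$$
where $c_0$ is absolute. We count the edges in four groups.

*Edges inside $Y$.* There are at most $3(y+g)$ by (F3).

*Pieces with at most two terminals.* Among components of $G-Y$ with the same two-element neighbourhood, form as many disjoint pairs as possible. Each pair gives a local piece, as does each component with at most one neighbour. These pieces are irreducible, so Lemma 5 shows that they are non-planar. By (F4) there are at most $g$ of them. They contain at most $2r^2g$ edges.

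*Remaining planar pieces.* The unpaired components with two neighbours contract to distinct edges on $Y$, so there are at most $3(y+g)$ of them.

Now contract each component with at least three neighbours to a vertex. The resulting simple bipartite graph between these vertices and $Y$ has $e$ edges, where $e\le2(y+e/3+g)$ by (F3). Hence $e\le6(y+g)$.

Thus $\sum|N(K)|\le12(y+g)$ over all remaining components. By Proposition 11, those with $A_K$ planar contribute at most $12\kappa_0(y+g)$ edges.

*Remaining non-planar pieces.* Here we follow [MW]. Given a family $\mathcal K$ of components, call a vertex of $Y$ *heavy* if it is adjacent to at least eight members of $\mathcal K$.

If $|\mathcal K|>8g$, then some member has at most two heavy neighbours. Otherwise, the number $e$ of adjacent pairs consisting of a heavy vertex and a member satisfies
$$3|\mathcal K|\le e\le2(e/8+e/3+g),$$
which gives $e\le24g$ and $|\mathcal K|\le8g$.

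Start with all remaining components $K$ for which $A_K$ is non-planar. While more than $8g$ remain, select one with at most two heavy neighbours in the current family. Discard it and all members that share a non-heavy neighbour with it. Each step discards at most $7r^2$ members.

Each selected piece meets the union of the later selected pieces in at most two vertices. By (F4), there are at most $g$ steps. So the family initially had at most $(8+7r^2)g$ members, each contributing at most $r^2$ edges.

Adding the four contributions gives
$$m\le(3+12\kappa_0)(y+g)+(10+7r^2)r^2g.$$
The constant $\kappa_0$ does not depend on $r$. Choose $r$ so that $(3+12\kappa_0)c_0/\sqrt r\le\frac12$. Substituting (2) gives $m\le\kappa g$ for an absolute constant $\kappa$. ∎

**Proof of Theorem 1.** With $r$ fixed, there are finitely many possible local pieces up to isomorphism. Fix a table that lists, for each reducible one, a proper minor and a lifting procedure.

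Repeatedly delete loops, duplicate edges and isolated vertices, and replace a reducible local piece by its listed minor. Each step preserves $\mu$ and decreases $\|G\|$. Let $G^*$ be the final graph. Statements 1 and 2 follow from Proposition 13 and (F2).

There are $O(|V(G)|)$ clusters, and they can be listed in linear time. Those with two neighbours can be grouped by neighbourhood using bucket sort. Within each group, it suffices to inspect two clusters for each isomorphism class of $A_K$. So each step takes linear time, and there are at most $\|G\|$ steps. Running the lifting procedures in reverse order proves statement 3. ∎

**Proof of Corollary 2.** Let $G$ be an excluded minor. Deleting an edge lowers the Euler genus by at most two, so $\mathrm{eg}(G)\le g+2$. The minor $G^*$ is also outside the class. Hence $G^*=G$. ∎

**Proof of Corollary 3.** Given $(G,g)$, answer no if $G^*$ has more than $\kappa g$ edges. Otherwise $(G^*,g)$ is an equivalent instance with $O(g)$ edges.

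For the approximation, take *any* ribbon structure on $G^*$. It has $\gamma\le|E(G^*)|\le\kappa\cdot\mathrm{eg}(G)$. Lift it to $G$. If a non-orientable surface is required, add one cross-cap. ∎

## 6. Orientable genus

The surgery in Lemma 6 and the flips in Lemma 8 may destroy orientability. Theorem 4(a) shows that this limitation is real.

The *face-width* of an embedded graph is the least number of points in which a non-contractible closed curve meets it.

**Proof of Theorem 4(a).** Put $k=2h+2$, and take a minor-minimal graph embedded in the projective plane with face-width $k$. By Randby [R], it has $2k^2-k$ edges. By Fiedler, Huneke, Richter and Robertson [FHRR], a projective-plane graph of face-width $j\ge3$ has orientable genus $\lfloor j/2\rfloor$.

Our graph therefore has orientable genus $h+1$. Deleting or contracting any edge lowers the face-width to $k-1$, and hence the genus to $h$. ∎

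For part (b), we measure how far a ribbon structure $\Pi$ on $G$ is from being orientable. We may ignore isolated vertices. Let $\nu(\Pi)$ be the least number of vertices whose deletion makes $\Pi$ orientable.

Orient each band of $\Pi$. Call a corner *bad* if the two band ends beside it induce opposite orientations of the vertex disc. Let $\tau(\Pi)$ be the least possible number of bad corners.

Computing $\tau$ means minimizing the number of violated equations of the form $x+y=c$ over $\mathbb F_2$. This is an instance of Min UnCut, after replacing each equation $x+y=0$ by $x+z=1$ and $z+y=1$ with a new variable $z$.

Mohar and Schrijver [MS] related orientable genus to curves that block non-orientability, with an additive error depending on the surface. The next lemma loses a constant factor, but its error is linear in the Euler genus.

**Lemma 14.** *Write $\gamma,\nu,\tau$ for these parameters of $\Pi$, and let $h=\mathrm{og}(G)$.*

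*(a) From band orientations with $t$ bad corners, one can construct an orientable embedding of genus at most $\gamma/2+t$.*

*(b) $\nu\le\tau\le3(\nu+\gamma)$.*

*(c) $\nu\le15(\gamma+h)$.*

*Proof.* (a) Cut the vertex discs into sectors at their bad corners. The result is orientable, has Euler genus at most $\gamma$, and has at most $t$ extra vertices. Identify the copies again, using one handle per extra vertex.

(b) Deleting the vertices with bad corners shows that $\nu\le\tau$.

The *radial graph* has a node for each vertex and each face of $\Pi$, and an edge for each corner. It is cellularly embedded in the capped surface, with one quadrilateral face for each edge of $G$. The bad corners form a subgraph $\Gamma$ in which every degree is even. Reversing a band adds the boundary of its quadrilateral to $\Gamma$, modulo 2. Thus $\tau$ is the least size of an even subgraph homologous to $\Gamma$ over $\mathbb F_2$.

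Suppose $\Pi-X$ is orientable, and every vertex of $X$ is within radial distance $d$ of a set $P$ of nodes. We show that
$$\tau\le(2d+3)(|P|+\gamma).\tag{3}$$

Orient the bands so that all bad corners are at $X$. Then $\Gamma$ lies in the subgraph $J$ induced by the nodes within distance $d+1$ of $P$. Take a breadth-first search forest of $J$ rooted at $P$. Add at most $|P|$ edges to obtain a spanning tree of each component of $J$. Then add at most $\gamma$ edges whose fundamental cycles span the image of $J$ in homology.

The resulting graph contains an even subgraph homologous to $\Gamma$. Each of its edges is an added edge, or lies on the forest path from an end of an added edge to its root. This proves (3). Taking $P=X$ and $d=0$ proves (b).

(c) We prove by induction on $\gamma$ that $\nu\le15(\gamma+h)-2$ when $G$ is connected and $\gamma\ge1$. Components with $\gamma=0$ have $\nu=0$, so summing over components then gives (c).

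Suppose first that the face-width is at most two. Delete the at most two vertices on a non-contractible simple closed curve that otherwise avoids $G$. The ribbon structure of each remaining component has Euler genus less than $\gamma$. Suppose $j$ of them have positive Euler genera $\gamma_1,\dots,\gamma_j$. Induction and (F1) give
$$\nu\le2+15\Bigl(\sum_i\gamma_i+h\Bigr)-2j.$$
This suffices, since $\sum_i\gamma_i\le\gamma$, with strict inequality if $j\le1$.

Now suppose the face-width is at least three. We use the following standard structure [MT, §5.5]. The graph $G$ arises from a simple 3-connected graph, embedded in the same surface with face-width at least three, by replacing edges with plane graphs drawn along them and attaching plane graphs at single vertices. These operations do not increase $\nu$ or decrease $h$. So we may assume that $G$ is simple and 3-connected. Its faces are then bounded by induced cycles, and two faces meet in at most a vertex or an edge.

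Fix an orientable ribbon structure $\Pi'$ of genus $h$ on $G$. Call a face of $\Pi$ *lost* if its cycle does not bound a face of $\Pi'$. Let $P$ be a maximal family of lost faces such that no face of $\Pi$ meets two of them. In particular, their cycles are disjoint.

We claim that $|P|\le h$. Let $F\in P$. Take the union of the paths $F'-V(F)$ over all other faces $F'$ meeting $F$. Going around $F$ shows that this union is connected and contains all neighbours of $F$ outside $F$. It avoids every member of $P$.

In $\Pi'$, edges leave $F$ on both sides, because $F$ is lost. Hence there is a closed curve that crosses $F$ once and avoids the other members of $P$. The members of $P$ are therefore disjoint, homologically independent cycles in $\mathbb S_h$. This proves the claim.

Let $X$ be the set of vertices on lost faces. By maximality of $P$, each is within radial distance five of $P$. An orientation of $\Pi'$ directs the faces that are not lost, and any two of these traverse a common edge in opposite directions. This orients $\Pi-X$. By (3),
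$$\nu\le\tau\le13(h+\gamma)\le15(\gamma+h)-2.\qquad∎$$

**Proof of Theorem 4(b).** Suppose we have an $\alpha$-approximation for Min UnCut. Given $G$ with orientable genus $h$, use Corollary 3 to find $\Pi$ with $\gamma(\Pi)\le\kappa\cdot\mathrm{eg}(G)\le2\kappa h$. Lemma 14 gives
$$h\le\tfrac12\gamma(\Pi)+\tau(\Pi)=O(h).$$
Approximating $\tau(\Pi)$ therefore approximates $h$ within $O(\alpha)$. Lemma 14(a) turns an approximate solution into an embedding. The algorithm of [ACMM] gives $\alpha=O(\sqrt{\log n})$.

Conversely, let $H$ have $m$ edges and Min UnCut value $u$. Bipartiteness is easy to test, so assume $u\ge1$. Put $b=30m$. Take a ribbon structure on $H$ with oriented vertex discs and every band twisted.

Draw a $(bm+1)\times(bm+1)$ grid in each vertex disc. Along each band, draw $b$ disjoint edges joining the top rows of the two grids, using distinct top-row vertices for all these edges. This gives a graph $G$ with a ribbon structure $\Pi$ satisfying $\gamma(\Pi)\le m$.

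We claim that $\nu(\Pi)=bu$. For the upper bound, take an optimal set of $u$ edges of $H$, and delete one end of each of the $b$ edges in each corresponding band.

For the lower bound, suppose $\Pi-X$ is oriented and $|X|\le bm$. Every grid has a row avoiding $X$. Colour the corresponding vertex of $H$ according to whether the orientation along this row agrees with that of its disc. All columns avoiding $X$ meet this row and so are oriented in the same way.

At least $u$ edges of $H$ are monochromatic. Their bands are twisted. So for each of the $b$ edges in such a band, $X$ meets one of the two columns at its ends. All these columns are disjoint, and hence $|X|\ge bu$.

Lemma 14 now gives
$$mu\le\frac{bu}{15}-m\le\mathrm{og}(G)\le\frac m2+3(bu+m)\le94mu.$$
An approximation of $\mathrm{og}(G)$ therefore gives one of $u$, with a loss of a factor of at most $94$. ∎

It remains open whether every excluded minor for $\mathbb S_h$ has $O(h^2)$ edges, which would match Theorem 4(a).
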